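\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rot}{\operatorname{Rot}}
\newcommand{\Wig}{\operatorname{Wig}}
\newcommand{\Sh}{\operatorname{Sh}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
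\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\title{Robust transitivity on spheres and on parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct robustly transitive and stably ergodic diffeomorphisms on every closed orientable manifold of dimension at least four that has three independent vector fields. This includes the spheres $S^7, S^{11}, S^{15},\dots$ The examples are partially hyperbolic, and they are $C^0$-dense among the volume-preserving diffeomorphisms isotopic to the identity.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that, from dimension four on, robust transitivity requires very little from the topology of a manifold. Three independent vector fields are enough. No condition on the fundamental group is needed, and the diffeomorphism can be as close to the identity as we like in the $C^0$ topology.

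A diffeomorphism is \emph{robustly transitive} if it and all its $C^1$-small perturbations have a dense orbit. After the Anosov maps, examples were found by Shub \cite{Shub} and Ma\~n\'e \cite{Mane}, by Bonatti and D\'iaz using blenders \cite{BD}, and by Bonatti and Viana \cite{BV}. Each of these constructions starts from an Anosov diffeomorphism or an Anosov flow, and inherits its topology. In the other direction, a robustly transitive diffeomorphism has a dominated splitting \cite{BDP}, and this excludes the spheres of even dimension. Deciding which manifolds and which isotopy classes contain robustly transitive maps is a basic problem of the theory, and so is the same question for stable ergodicity. We refer to the surveys \cite{Bonatti,Potrie}.

Recent work has concentrated on recognizing robust transitivity once a partially hyperbolic map is given. Crovisier and Potrie \cite{CP} do so for an open and dense set of maps with one-dimensional center. Cantarino, Hammerlindl and Tucker \cite{CHT} reduce it to finitely many conditions on cones, quadratic forms and families of curves, which a computer can check. Their conditions make sense on any closed manifold, and they verify them for a derived-from-Anosov family on $\bbT^3$. Here we keep these three kinds of objects and reverse the problem: we start from the manifold, and build a map for which such conditions hold.

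The closest earlier construction is due to Gogolev, Ontaneda and Rodriguez Hertz \cite{GOR}. In each dimension $n\ge6$ they found a simply connected manifold with an ergodic partially hyperbolic diffeomorphism. Their examples come from torus bundles, and the hyperbolicity comes from an automorphism of the fiber. To our knowledge, the literature contains no robustly transitive or stably ergodic diffeomorphism of a sphere, and none isotopic to the identity on a torus.

\subsection{Setting and statements}

Let $M$ be a closed connected manifold of dimension $n$ with a volume form $\vol$. A \emph{3-frame} is a triple of vector fields that are linearly independent at every point. Partial hyperbolicity always refers to a splitting $E^s\oplus E^c\oplus E^u$ into three non-zero bundles. The remaining definitions are in Section~\ref{sec:prelim}.

\begin{maintheorem}\label{thmA}
Suppose that $n\ge4$ and that $M$ has a 3-frame $e$. Let $h$ be a smooth diffeomorphism preserving $\vol$ such that $h_*e$ is homotopic to $e$ through 3-frames; for instance, let $h$ be isotopic to the identity. Then every $C^0$-neighborhood of $h$ contains a smooth diffeomorphism $f$, preserving $\vol$ and isotopic to $h$, such that:
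\begin{enumerate}
\item $f$ is partially hyperbolic, with $\dim E^s=\dim E^u=1$;
\item every diffeomorphism $C^1$-close to $f$ is topologically mixing, and so $f$ is robustly transitive;
\item $f$ is stably ergodic, and in fact stably Bernoulli.
\end{enumerate}
\end{maintheorem}

The bound $n\ge4$ is optimal. By Burago and Ivanov \cite{BI}, there is no partially hyperbolic diffeomorphism on $S^3$, and none homotopic to the identity on $\bbT^3$.

\begin{maincorollary}\label{corB}
The sphere $S^n$ carries a robustly transitive partially hyperbolic diffeomorphism if and only if $n\in\{7,11,15,\dots\}$. The same holds with ``stably ergodic'' in place of ``robustly transitive''.
\end{maincorollary}

\begin{maincorollary}\label{corC}
There are diffeomorphisms with properties (1)--(3):
\begin{itemize}
\item isotopic to the identity on every closed connected parallelizable manifold of dimension at least four, and so on every compact connected Lie group of such a dimension;
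\item isotopic to the identity on $S^3\times S^k$, for every $k\ge1$;
\item isotopic to any given element of $\mathrm{SL}(n,\bbZ)$ on $\bbT^n$, for every $n\ge4$.
\end{itemize}
\end{maincorollary}

The case of $S^3\times S^2$ also answers \cite[Question 1.3]{GOR}, which asks whether a simply connected 5-manifold can support a partially hyperbolic diffeomorphism. Our method says nothing about manifolds without a 3-frame. In particular, we do not decide whether $S^5,S^9,\dots$ carry robustly transitive maps with a weaker kind of splitting.

We now describe the idea. Use the 3-frame to define approximate coordinates $(a,b,c)$ at a very small scale, and let $y$ denote the other coordinates. Suppose that a function $\psi$ increases with $a$ and decreases with $c$. For large $T$, the shear $b\mapsto b+T\psi$ sends a cone around $\partial_a$ into a thin cone around $\partial_b$, and its inverse does the same to a cone around $\partial_c$. Three such shears, with the coordinates permuted cyclically, would give a partially hyperbolic map.

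A bounded function cannot be monotone in this way. We therefore let $\psi$ fall back abruptly across many small and very thin plates. Inside a plate, the unstable direction makes a U-turn through a $y$-direction; this is where the fourth dimension is used. The next shear copes with these U-turns by tilting its own plates, which must then be much smaller than the old ones. It seems that the process can never close up. However, a thin plate can be made wide without changing its volume, and this restores the scale after each step. The same stretching expands the center direction along orbits that visit the plates, and it is the source of robust transitivity.

The U-turns are related to the corrugations of Nash and Gromov \cite{Nash,Gromov} and to Wilson's plugs \cite{Wilson}. Composing maps that carry one pair of cone fields into another is the method of \cite{BGHP}. Our criterion for robust transitivity is a variant of the arguments in \cite{BD,PS}.

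\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the definitions and the published results that we use. Section~\ref{sec:criterion} proves the criterion for robust transitivity. Section~\ref{sec:construction} constructs a map that satisfies the criterion and deduces the statements above. A combinatorial lemma, used to place the plates, is proved in Appendix~\ref{app}. No part of the proof uses a computer.

\section{Preliminary concepts}\label{sec:prelim}

\subsection{Partial hyperbolicity}\label{sec:ph}

A diffeomorphism $f$ is \emph{partially hyperbolic} if it has an invariant dominated splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. The property is $C^1$-open, and the bundles depend continuously on $f$. The bundles $E^s$ and $E^u$ are tangent to the \emph{stable} and \emph{unstable foliations}. In this paper both are one-dimensional, and we call a non-trivial arc in a leaf a \emph{stable} or \emph{unstable arc}.

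We use the standard cone criterion, see \cite{CPnotes}. Let $n\ge3$, and let $\Cone^u,\Cone^s$ be continuous fields of closed quadratic cones, each around a line. Suppose that $Df$ maps the non-zero vectors of $\Cone^u$ into its interior and expands them uniformly, and that $Df^{-1}$ does the same for $\Cone^s$. Then $f$ is partially hyperbolic, with line bundles $E^u\subset\Cone^u$ and $E^s\subset\Cone^s$.

\subsection{Hyperbolic sets}\label{sec:hyp}

For a compact set $K$, put $\Lambda_f(K)=\bigcap_{l\in\bbZ}f^l(K)$. Let $Q$ be a continuous non-degenerate quadratic form on $TM$ with $Q(Df\,w)>Q(w)$ for all non-zero vectors over $\Lambda_f(K)$. Then $\Lambda_f(K)$ is hyperbolic, and its unstable dimension is the number of positive squares of $Q$ \cite{Lewowicz,Wilczak}. For $g$ close to $f$, the set $\Lambda_g(K)$ lies in a small neighborhood of $\Lambda_f(K)$, and it is hyperbolic with the same dimensions.

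We write $W^s(p)$ and $W^u(p)$ for the full stable and unstable manifolds of a hyperbolic periodic point $p$.

\subsection{Robust transitivity and stable ergodicity}

A diffeomorphism $g$ is \emph{topologically mixing} if, for all non-empty open sets $U$ and $U'$, the set $g^l(U)$ meets $U'$ for every large $l$. We call $f$ \emph{robustly mixing} if this holds for all $g$ in a neighborhood of $f$ in $\Diff^1(M)$. The maps $g$ need not preserve the volume. A map $f\in\Diff^2_{\vol}(M)$ is \emph{stably ergodic} (\emph{stably Bernoulli}) if every $g\in\Diff^2_{\vol}(M)$ that is $C^1$-close to $f$ is ergodic (Bernoulli) for the volume.

\begin{theorem}[{\cite{BC} and \cite[Theorems 2 and 3]{AC}}]\label{thm:generic}
For $f$ in a residual subset of $\Diff^1_{\vol}(M)$, the manifolds $W^s(p)$ and $W^u(p)$ of every hyperbolic periodic point $p$ are dense in $M$.
\end{theorem}

\begin{theorem}[\cite{Avila}]\label{thm:avila}
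$\Diff^\infty_{\vol}(M)$ is $C^1$-dense in $\Diff^1_{\vol}(M)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem A$'$]{ACW}}]\label{thm:acw}
Among the partially hyperbolic maps in $\Diff^2_{\vol}(M)$, the Bernoulli ones contain a $C^1$-open and dense subset.
\end{theorem}

\section{Criterion for robust transitivity}\label{sec:criterion}

The hypotheses below are a form of the SH property of Pujals and Sambarino \cite{PS}, for both $G$ and $G^{-1}$. They play the role that the blender has in \cite{CHT}. Because the volume is preserved, we will not have to check that any invariant manifold is dense.

\begin{proposition}\label{prop:criterion}
Let $G\in\Diff^1_{\vol}(M)$ be partially hyperbolic with $\dim E^s=\dim E^u=1$. Suppose that there are compact sets $K^u,K^s$ and a neighborhood $\Ucal$ of $G$ in $\Diff^1(M)$ such that:
\begin{enumerate}
\item $E^{cu}$ is uniformly expanded over $\Lambda_G(K^u)$, and $E^{cs}$ is uniformly contracted over $\Lambda_G(K^s)$;
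\item for $g\in\Ucal$, every unstable arc has a point whose forward orbit eventually stays in $K^u$, and every stable arc has a point whose backward orbit eventually stays in $K^s$.
\end{enumerate}
Then $G$ is a $C^1$-limit of maps in $\Diff^\infty_{\vol}(M)$ that are robustly mixing and stably Bernoulli.
\end{proposition}

\begin{proof}
After shrinking $\Ucal$, there are $C\ge1$, $k\ge1$, $\rho>0$ and an open set $O$ with the following properties for all $g\in\Ucal$.
\begin{itemize}
\item If $d(x,x')\le\rho$, then the unstable leaf of $x'$ contains a point $\exp_x w$ with $w\in E^{cs}_g(x)$ and $|w|\le C\,d(x,x')$.
\item $O$ contains $\Lambda_g(K^s)$. For $x\in O$ and $w\in E^{cs}_g(x)$ with $|w|\le C\rho$, we have $d(g^k(\exp_xw),g^k(x))\le|w|/(2C)$.
\end{itemize}
Indeed, $C$ comes from the transversality of $E^u$ and $E^{cs}$, then $k$ and $O$ come from (1), and $\rho$ is chosen last.

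We claim that an unstable leaf $\Lcal$ of $g\in\Ucal$ is dense as soon as all its iterates are $\rho/2$-dense. Let $x$ be a point whose backward orbit eventually stays in $K^s$. Then $g^{-l}(x)\in O$ for all $l\ge l_0$. The distances $d_l=d(g^{-l}(x),g^{-l}(\Lcal))$ are at most $\rho/2$, and the two properties give $d_{l-k}\le d_l/2$ for $l\ge l_0$. Hence $d_{l_0}=0$, and $x\in\overline\Lcal$. Such points $x$ are dense by (2), which proves the claim. We may assume that the same claim holds for stable leaves.

Take $f\in\Ucal$ as in Theorem~\ref{thm:generic}. The sets $\Lambda_f(K^s)$ and $\Lambda_f(K^u)$ are hyperbolic, and they are non-empty by (2). The Anosov closing lemma gives hyperbolic periodic points $p$ and $q$ with $\dim W^u(p)=\dim W^s(q)=1$. Thus $W^u(p)$ is an unstable leaf and $W^s(q)$ is a stable leaf. Each has finitely many iterates, and all of them are dense. The manifold $W^u(q)$ is dense and is a union of unstable leaves, so it meets $W^s_{\rm loc}(p)$ transversely.

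For $g$ close to $f$, the iterates of $W^u(p_g)$ and $W^s(q_g)$ are still $\rho/2$-dense. By the claim, these two leaves are dense. The transverse intersection also persists, so the inclination lemma gives $W^s(q_g)\subset\overline{W^s(p_g)}$. Therefore both $W^s(p_g)$ and $W^u(p_g)$ are dense.

Let $\pi$ be the period of $p$, and let $U,U'$ be non-empty open sets. For $0\le i<\pi$, the set $g^i(U)$ meets $W^s(p_g)$. By the inclination lemma, $g^{i+l\pi}(U)$ meets $U'$ for all large $l$. Hence $f$ is robustly mixing. This is an open property, so Theorems~\ref{thm:avila} and~\ref{thm:acw} finish the proof.
\end{proof}

\section{Construction}\label{sec:construction}

We now build a map $G$, close to $h$, that satisfies the hypotheses of Proposition~\ref{prop:criterion}. There are four parts:
\begin{enumerate}[label=(\Roman*)]
\item placing the plates and stretching them (Sections~\ref{sec:charts}--\ref{sec:parking});
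\item defining the steps $f_j$ whose composition gives $G$ (Section~\ref{sec:step});
\item checking the cone conditions (Section~\ref{sec:cones});
\item finding the hyperbolic sets and the curves that lead to them (Section~\ref{sec:gates}).
\end{enumerate}

\begin{notation}
Put $m=n-3\ge1$. The parameters are chosen in the order
\[
H,\quad L,\quad \alpha_0,\quad \alpha_*,\quad \delta,\quad S,\quad A,\quad T,\quad N,\quad \eps .
\]
The Latin ones are large and the Greek ones are small, each in terms of those before it. The number $H$ depends only on $n$. We write $C_0,c_0$ for positive constants that depend only on $n$, and $O_0(\cdot)$ for the corresponding error terms. The constants $C,c$ and the error terms $O(\cdot)$ may depend on the parameters up to $A$, but \emph{not on $T$, $N$ or $\eps$}.
\end{notation}

\subsection{Charts}\label{sec:charts}

By hypothesis, there is a smooth path of 3-frames $(e^\tau_0,e^\tau_1,e^\tau_2)$, $\tau\in[0,1]$, such that $h$ carries the frame at $\tau=1$ to the frame at $\tau=0$. Choose a path of Riemannian metrics $g^\tau$ that make these frames orthonormal, with $g^1=h^*g^0$. After rescaling them on the orthogonal complement of the frame, they all have volume form $\vol$.

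Let $R=\eps^{-1/10}$, and let $r$ be a multiple of $3$ nearest to $\eps^{-1/2}$. At \emph{time} $j\in\{0,\dots,r\}$ we use the metric $\eps^{-2}g^{j/r}$ and the unit vector fields $e_j,e_{j+1},e_{j+2}$ along the frame with $\tau=j/r$, with indices modulo $3$.

A \emph{chart of time $j$} is obtained as follows. Complete $(e_j,e_{j+1},e_{j+2})$ to an orthonormal basis at some point, take exponential coordinates on the ball of radius $R^2$, and reparametrize the last coordinate so that the chart preserves volume. We denote the coordinates by
\[
(x,\nu,y)\in\bbR^2\times\bbR\times\bbR^m .
\]
Take two overlapping charts of equal or consecutive times. Their transition map differs from a Euclidean isometry that matches the three frame directions by an error of order $\eps R^4+R^2/r$, in every $C^k$ norm. This error tends to $0$ with $\eps$. A \emph{segment} is a straight segment in a chart.

\subsection{Plates}\label{sec:plates}

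The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:forest}
There is $H=H(n)\ge10$ such that the following holds for small $\eps$. Let $d$ be obtained from the metric of time $j$ by dividing lengths along $e_j$, $e_{j+1}$, $e_{j+2}$ and their orthogonal complement by four constants in $[1,100R]$. Then there is a finite set of points of $M$, each labelled $u$ or $s$, such that for the metric $d$:
\begin{enumerate}
\item distinct points are at distance at least $10$;
\item every segment of length $H$ passes within $1/100$ of a point of each label.
\end{enumerate}
\end{lemma}

For $0\le j<r$, apply the lemma to the metric $d_j$ in which lengths along $e_j$ and $e_{j+1}$ are divided by $R$. Center a chart of time $j$ at each of the resulting points. At time $r$, use the preimages under $h$ of the points and charts of time $0$.

\begin{definition}
In each of these charts, put
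\[
t=N\nu,\qquad p=(y,x/R),\qquad \|p\|=\max(|y|,|x|/R).
\]
The set $\{|t|\le12,\ \|p\|\le1\}$ is a \emph{$u$-plate} or an \emph{$s$-plate} of time $j$, according to the label. It contains two \emph{zones} $Z_0\subset Z$ and a \emph{gate} $\Gamma$:
\begin{gather*}
Z_0=\{|t|\le2,\ \|p\|\le0.4\},\qquad Z=\{|t|\le3,\ \|p\|\le0.5\},\\
\Gamma=\{4\le t\le5,\ \|p\|\le0.7\}.
\end{gather*}
\end{definition}

The boxes $\{|x|\le2R,\ \nu^2+|y|^2\le4\}$ around the plates of a given time are disjoint.

We fix some smooth functions, which depend only on $n$. All cut-off functions take values in $[0,1]$.
\begin{itemize}
\item $\zeta$ is an even cut-off, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.
\item $\chi_k(p)$ is a product of cut-offs in $|y|$ and in $|x|/R$. It equals $1$ for $\|p\|\le k/10$ and is supported in $\|p\|<(k+1)/10$.
\item $I$ and $J$ are odd and non-decreasing. We require $I'>0$ on $[-H-1,H+1]$, $I=1$ on $[H+2,\infty)$, and $J=1$ on $[1/4,\infty)$.
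\item $\varphi=\chi_8(p)\zeta(t/6)$ and $\varphi^\circ=(1-\chi_3(p)\zeta(t))\varphi$. Their primitives in $t$ that vanish at $t=0$ are $F$ and $F^\circ$.
\end{itemize}

The U-turn is described by an angle $\theta(t,p)=\chi_2(p)\theta_0(t)$. Here $\theta_0:\bbR\to[-1,\pi]$ is even, supported in $(-1,1)$, equal to $\pi$ on $[-1/4,1/4]$, and negative somewhere. We take its negative part so small that $\kappa^{-1}\int\sin(\kappa\theta_0)\,dt>0$ for all $\kappa\in[0,1]$, where the value at $\kappa=0$ is the limit. Let $\beta\ge0$ be an even bump function supported in $\{\theta_0<0\}$, and put
\[
\lambda(t,p)=1-\beta(t)\,\frac{\int\sin(\kappa\theta_0)}{\int\beta\sin(\kappa\theta_0)},\qquad \kappa=\chi_2(p).
\]
Then $\lambda\ge1$ is smooth, and $\lambda\sin\theta$ is even in $t$ with integral zero. Integrating twice, we obtain a function $\Phi$, supported in the interior of $Z_0$, with
\[
\partial_t^2\Phi=\lambda\sin\theta .
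\]
We also fix a function $\omega(t,p)$, odd in $t$ and supported in the interior of $Z$, with
\[
\partial_t\omega=\lambda\cos\theta\quad\text{on }Z_0 .
\]
These choices give
\begin{equation}\label{eq:profiles}
\theta=0\text{ where }\varphi^\circ\ne0,\qquad \theta=\pi\text{ where }\chi_1J'\ne0,\qquad \varphi^\circ=\varphi\text{ outside }Z_0 .
\end{equation}

\subsection{Parking the plates}\label{sec:parking}

\emph{Step $j$} goes from time $j$ to time $j+1$. During this step, the plates of time $j$ are \emph{old} and those of time $j+1$ are \emph{new}. The old $u$-plates and the new $s$-plates will be stretched and moved to separate places. We say that they are \emph{parked}. The new $u$-plates and the old $s$-plates keep their size, and we call them \emph{discs}.

Apply Lemma~\ref{lem:forest} to the metric $d_j'$ in which lengths along the frame are divided by $100R$, and the orthogonal ones by $100S$. The resulting points are the \emph{garages} of step $j$. Each plate $i$ that has to be parked is assigned a garage with the same label. By following a segment in a $y$-direction, we can choose one whose coordinates in the chart of the plate satisfy
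\[
|(x^*,\nu^*)|\le2R,\qquad |y^*|\le200SH .
\]
The hyperplanes $\nu\in\nu^*+100H\bbZ$ are the \emph{slots} of the garage. Choose a level $\nu_i$ within $1$ of a slot nearest to $\nu=0$. The parked position of the plate is its image under the volume-preserving map
\[
\mathsf A_i(x,\nu,y)=(x,\ \nu_i+S^{-m}\nu,\ y^*+Sy).
\]
The coordinates $(t,p)$, the zones and the functions above are carried along by $\mathsf A_i$.

Two plates of the same time are \emph{neighbors} if their centers are within $10^4SH$ in the metric used to place them. A plate has at most $C$ neighbors. We can therefore choose the $\nu_i$ one at a time, so that each is at distance at least $c$ from the original levels of the plate and of its neighbors, and from the parked levels of its neighbors.

\begin{lemma}\label{lem:parking}
There is a volume-preserving diffeomorphism $P^u_j$, isotopic to the identity, that equals $\mathsf A_i$ near each $u$-plate $i$ of time $j$, and equals the identity near each $s$-plate of time $j$. The displacement and each derivative of $P_j^u$ and of its inverse are bounded independently of $T,N,\eps$. On bounded subsets of a chart of time $j$, it has the form $(x,\nu,y)\mapsto(x,P(\nu,y))$, up to an error that tends to $0$ with $\eps$.

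There is a similar map $P^s_{j+1}$ that parks the $s$-plates of time $j+1$ and fixes the $u$-plates of that time.
\end{lemma}

\begin{proof}
Split the $u$-plates into at most $C$ classes, none containing two neighbors, and move one class at a time. Consider a plate $i$ when its turn comes, and work in its chart. The only possible obstacles are neighbors whose centers have $|x|\le4R$. In the $(\nu,y)$-space, their current positions and both positions of plate $i$ are, up to small errors, round $m$-discs in hyperplanes $\nu=\mathrm{const}$. There are at most $C$ of these $m$-discs, their radii are at most $S$, and they are at mutual distance at least $c$.

Shrink the $m$-disc of plate $i$ to a radius much smaller than $c$. Move it straight to $(\nu_i,y^*)$, making a detour around the rim of each obstacle on the way, and then expand it to radius $S$. This can be done by a path of volume-preserving affine maps ending at $\mathsf A_i$. Cutting off a potential of the generating vector field near the moving $m$-disc gives a divergence-free field on $\bbR^{1+m}$ that vanishes near the obstacles.

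The possible configurations form a compact family. The isotopy for one of them, followed by a small cut-off translation, works for all nearby ones. So the bounds on the field, and the sizes of the neighborhoods, are uniform. For large $N$, these neighborhoods contain the whole thickness of the plates.

Finally, multiply the field by $\zeta(|x|/R)$. It stays divergence-free, and its $x$-derivatives tend to $0$ with $\eps$. The fields of one class have disjoint supports, and $P^u_j$ is the composition of the resulting maps.
\end{proof}

\subsection{One step}\label{sec:step}

In step $j$ we write $(a,b,c,y)$ for the coordinates along $e_j,e_{j+1},e_{j+2}$ and their complement. Thus
\[
x=(a,b),\ \ \nu=c\quad\text{for old plates},\qquad x=(b,c),\ \ \nu=a\quad\text{for new plates}.
\]
We attach a map $k^+$ and a function $\Psi^+$ to the new plates. The objects $k^-$ and $\Psi^-$ attached to the old plates are defined by exchanging new with old, $u$ with $s$, and $a$ with $c$.

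\subsubsection*{Tilting}
On an old parked plate, put $V=\cos\theta\,\partial_a+\sin\theta\,\partial_{y_1}$. Let $\vartheta$ be the vector field that equals $\theta\,\partial_{y_1}$ on each old parked plate and vanishes elsewhere. In the chart of a new disc $i$, let $\vartheta_i(b,c)\in\bbR^m$ be the $y$-component of $\vartheta$ at the point $(0,b,c,0)$. Define
\[
\Theta_i(b,c)=\begin{pmatrix}0&-\vartheta_i^{\mathsf T}\\ \vartheta_i&0\end{pmatrix},\qquad \mathsf O_i=\exp\Theta_i ,
\]
acting on the $(a,y)$-space. The map $\Rot^+$ fixes $(b,c)$ and, in the box around disc $i$, sends
\[
(a,y)\longmapsto\exp\Big(-\zeta\big(\tfrac{|x|}{R}\big)\,\zeta\big(\tfrac{a^2+|y|^2}{2}\big)\,\Theta_i\Big)(a,y).
\]
It rotates concentric spheres, so it preserves volume. The \emph{tilted disc} is the preimage of the disc under $\Rot^+$. The \emph{tilted coordinates} are $(\nu,y)=\mathsf O_i^{-1}(a,y)$, together with the corresponding $t$ and $p$.

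\subsubsection*{Wiggling}
On each new disc, let $\Wig^+$ be the flow for time $S^{-1/2}$ of the divergence-free field
\[
-(\partial_{y_1}\Phi)\,\partial_t+(\partial_t\Phi)\,\partial_{y_1}.
\]
It is supported in the zones $Z_0$. We put $k^+=\Wig^+\circ\Rot^+$.

\subsubsection*{Shearing}
A disc is \emph{at a garage} if its center is within $d'_j$-distance $1$ of it. The \emph{amplitude} of a new disc $i$ is
\[
\alpha_i=\begin{cases}
1&\text{if it is at a $u$-garage},\\
\alpha_0&\text{if it is at an $s$-garage and within $3H$ of one of its slots},\\
A&\text{otherwise}.
\end{cases}
\]
(We never use $0$ as the index of a disc.) Each new disc contributes the function
\begin{equation}\label{eq:disc}
\psi_i=T\alpha_i\,\chi_1(p)\big(I(\nu)-J(t)\big)+T\alpha_*F^\circ(t,p)\,\zeta(\nu)+\sqrt S\,\omega(t,p),
\end{equation}
written in its tilted coordinates. The first term is a sawtooth: it rises slowly and falls inside the disc. Each new parked plate $l$ contributes the \emph{booster}
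\begin{equation}\label{eq:booster}
\psi_l=TL\,F(t,p)\,\zeta\Big(\frac{a-\nu_l}{10H}\Big).
\end{equation}
Its \emph{ramp} is the part of its support where $|a-\nu_l|\ge10H$. Let $\Psi^+$ be the sum of all the functions \eqref{eq:disc} and \eqref{eq:booster}, and put
\[
\Psi=\Psi^+-\Psi^- .
\]
At most $C$ terms are non-zero at any point, so $|\Psi|\le CT$.

Each term $\psi$ is odd under a reflection of the $(\nu,y)$-space of its chart, so it has integral zero there. The Poincar\'e lemma with parameters gives $\psi=\operatorname{div}\mathsf U$, where $\mathsf U$ is compactly supported, tangent to that space, and depends linearly on $\psi$. The field $\psi\,\partial_b-\partial_b\mathsf U$ is divergence-free. Moreover $\partial_b\mathsf U\to0$ with $\eps$, because $b$ is one of the $x$-coordinates of both the old and the new plates. Let $\Sh$ be the time-one map of the sum of these fields, taken with the signs they have in $\Psi$. The step is
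\begin{equation}\label{eq:step}
f_j=(P^s_{j+1})^{-1}\circ k^+\circ\Sh\circ(k^-)^{-1}\circ P^u_j .
\end{equation}
It is smooth, preserves $\vol$ exactly, and is isotopic to the identity. Its inverse has the same form after the exchange described above. Hence every statement about $f_j$ and $u$-plates has a counterpart for $f_j^{-1}$ and $s$-plates, and we only prove the former.

\subsubsection*{Flat limits}
Fix all the parameters except $\eps$. The maps above move points a bounded distance, and all maps and functions have derivatives bounded independently of $\eps$. Given sequences of values $\eps\to0$, of steps and of base points, a subsequence of all these objects converges in $C^\infty_{\rm loc}$, in charts centered at the base points. We call the result a \emph{flat limit}.

In a flat limit, the charts differ by isometries, and $x/R$ is a constant for each plate. Nothing depends on $b$, the parking maps act only on $(\nu,y)$, and $\Sh$ is the shear $b\mapsto b+\Psi$. A pointwise inequality that holds with a uniform margin in all flat limits also holds on $M$ for small $\eps$. We therefore make all pointwise estimates in flat limits.

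A disc is \emph{close} to a point if, in the chart of the disc, the point has $|x|\le2R$ and $|(\nu,y)|\le H+3$. At most $C_0$ discs are close to a given point, and the others have no effect there.

\begin{lemma}\label{lem:layout}
The following statements, and their counterparts, hold at every point $q$ of a flat limit.
\begin{enumerate}
\item Suppose that $q$ is in the zone $Z$ of an old parked plate, with coordinate $t$. Then every new disc close to $q$ satisfies
\[
\alpha_i=1,\qquad \mathsf O_i\partial_a=V(q)+O_0(1/S),\qquad |d\mathsf O_i|\le C_0|dt| .
\]
If $q$ is in no such zone, then $\mathsf O_i$ is the identity near $q$ for these discs.
\item A new disc close to $q$ has $\alpha_i=\alpha_0$ if $q$ lies in a new parked plate, and has $\alpha_i=A$ if $q$ lies in the ramp of one.
\item A parked plate meets no other parked plate, no disc of its own time (tilted or not), and no support of a booster of the other time. On its zone $Z$ and on its gate, the sum of the boosters of its own time has differential $TL\,dt$.
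\item Suppose that, for the new discs close to $q$, the vectors $\mathsf O_i\partial_a$ are within $1/(100H)$ of a common unit vector. Then $\sum_i\chi_1(p)I'(\nu)\ge c_0$ at $q$, where each term is written in the tilted coordinates of disc $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
A parked plate, the support of its booster, and the centers of the discs close to these sets are within $d'_j$-distance $1$ of its garage. Distinct garages are at distance at least $10$. Parked plates are within $2$ of a slot, while their ramps are at distance at least $9H$ from all slots. This gives the statements on amplitudes.

The rotation $\mathsf O_i$ is computed at a point with the same coordinate $c$ as $q$, whose coordinate $p$ in the parked plate differs from that of $q$ by at most $(H+3)/S$. Since $\theta$ is supported in $\{|t|<1,\ \|p\|<0.3\}$, we obtain (1). In particular, new discs are tilted only at $u$-garages, and old discs only at $s$-garages.

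The first part of (3) now follows from the choice of the levels $\nu_i$. The plates in one slot have the same center in $y$, and $\chi_8$ does not depend on $y$ for $|y|\le0.8$. So, on the zone $Z$ or the gate of one of them, the boosters of the others are locally constant. The boosters of other slots vanish there, and $\varphi=1$. This proves (3).

For (4), apply Lemma~\ref{lem:forest} to the segment of length $H$ that leaves $q$ in the common direction. It passes within $1/100$ of the center of a new disc, and for this disc $q$ has $\|p\|\le0.1$ and $|\nu|\le H+1$.
\end{proof}

\subsection{Partial hyperbolicity}\label{sec:cones}

We define the cones with all plates in their original positions. At time $j$, write a vector as $w=(w_1,w_2,w_\nu,w_y)$ along $e_j,e_{j+1},e_{j+2}$ and their complement. We use three functions:
\begin{itemize}
\item the \emph{weight} $\mu$ equals $1+N\varphi$ on the plates of both labels, and $1$ elsewhere;
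\item the \emph{tolerance} $\gamma\in[T^{-1/2},\delta]$ equals $\delta$ on the zones $Z_0$ of the $u$-plates and $T^{-1/2}$ outside their zones $Z$, with a fixed cut-off in between;
\item the \emph{axis} $V$ equals $(\cos\theta,\sin\theta\,\partial_{y_1})$ on the $u$-plates, and $(1,0)$ elsewhere.
\end{itemize}
Here $\partial_{y_1}$ is projected to the complement of the frame and normalized. Put $\widehat w=(w_1,Sw_y)$ and $[w]=\langle\widehat w,V\rangle$, and define
\[
\Cone^u_j=\big\{w:\ |\widehat w-[w]V|^2+w_2^2+\mu^2w_\nu^2\le\gamma^2[w]^2\big\}.
\]
On this cone, $c|w|\le|[w]|\le C|w|$. The cone $\Cone^s_j$ is defined by exchanging $w_1$ with $w_2$ and using the $s$-plates.

\begin{proposition}\label{prop:cones}
Let $w\in\Cone^u_j(q)$ with $[w]=1$, and put $q'=f_j(q)$ and $w'=Df_j\,w$.
\begin{enumerate}[label=(\alph*)]
\item The vector $w'$ is in the interior of $\Cone^u_{j+1}$, and $[w']\ge cT$.
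\item If $q'$ is not in the interior of the zone $Z$ of a $u$-plate, then the derivative of $\Psi\circ(k^-)^{-1}\circ P^u_j$ along $w$ is at least $cT$.
\item If $q'$ is in the part $\{|t|\le6,\ \|p\|\le0.8\}$ of a $u$-plate, then $dt(w')\ge cN$ and $\|dp(w')\|<dt(w')/100$. If also $t\ge3$, then $|w'|\ge cT\,dt(w')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tilde q$ and $\tilde w$ be the images of $q$ and $w$ under $(k^-)^{-1}\circ P^u_j$. The shear adds $d\Psi(\tilde w)\,\partial_b$ to $\tilde w$, so we first estimate $d\Psi(\tilde w)$. We write $\mu^-$ and $\mu^+$ for the old and new weights, carried along by the parking maps. There are three cases.

\smallskip
\emph{Case 1: $\tilde q$ is in no zone $Z$ of a parked plate.}
By Lemma~\ref{lem:layout}(1), nothing is tilted near $\tilde q$. At $q$ we have $\gamma=T^{-1/2}$ and $V=(1,0)$. The map $P^u_j$ has bounded derivative, which is diagonal wherever $\mu>1$. The map $(\Wig^-)^{-1}$ has bounded derivative in the coordinates $(t,y)$, and $\mu=1+N$ on its support. Hence
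\begin{equation}\label{eq:straight}
\tilde w_a=1,\qquad |\tilde w_b|+\mu^-|\tilde w_c|+|\tilde w_y|\le CT^{-1/2}.
\end{equation}
Near $\tilde q$, the function $\Psi^+$ depends only on $(a,y)$, and $\Psi^-$ only on $(c,y)$. Formulas \eqref{eq:disc} and \eqref{eq:booster} give $|\partial_c\Psi^-|\le CT\mu^-$ and $|\partial_y\Psi^\pm|\le CT$. Therefore
\[
d\Psi(\tilde w)=\partial_a\Psi^++O(\sqrt T).
\]
We separate the terms that come from differentiating in the coordinate $t$ of a new plate, and write
\begin{equation}\label{eq:main}
d\Psi(\tilde w)=TD+N\,d\nu(\tilde w)\,E+TLNS^m\varphi ,
\end{equation}
where
\begin{equation}\label{eq:E}
E=T\alpha_*\varphi^\circ-T\alpha_i\chi_1J'+\sqrt S\,\partial_t\omega .
\end{equation}
The second term of \eqref{eq:main} is present only if $\tilde q$ is in a new disc $i$, and then $d\nu(\tilde w)=1$. The third is present only if $\tilde q$ is in a new parked plate.

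We claim that $c\le D\le C$. The upper bound is clear. By Lemma~\ref{lem:layout}(4), the sawtooth terms contribute at least $c_0\alpha_0$ to $D$. The terms with $\alpha_*$ contribute $O_0(\alpha_*)$, which is much smaller. The boosters contribute only on their ramps, and at most $C$ in absolute value, with $C$ independent of $A$. On the ramps, the sawtooth terms contribute at least $c_0A$ by Lemma~\ref{lem:layout}(2). The remaining error is $O(T^{-1/2})$. The claim follows for large $A$ and $T$.

\smallskip
\emph{Case 2: $\tilde q$ is in the zone $Z$ of an old parked plate.}
Here $k^-$ is the identity, and $P^u_j$ multiplies $w_y$ by $S$. Let $t^-$ be the coordinate $t$ of this plate. The definition of the cone gives
\[
|(\tilde w_a,\tilde w_y)-V|\le\delta,\qquad|\tilde w_b|\le\delta,\qquad|dt^-(\tilde w)|\le\delta .
\]
By Lemma~\ref{lem:layout}(1), the tilted coordinates of every new disc close to $\tilde q$ satisfy
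\[
d\nu(\tilde w)=1+O_0(\delta),\qquad dp(\tilde w)=O_0(\delta).
\]
So \eqref{eq:main} holds again, without its third term, and with ``disc'' meaning the tilted disc. The contributions to $D$ are as follows.
\begin{itemize}
\item The new discs have amplitude $1$. By Lemma~\ref{lem:layout}(4), they contribute at least $c_0-C_0(\delta+\alpha_*)-C/T$.
\item The old discs have amplitude $\alpha_0$ and do not contain $\tilde q$. They contribute $O_0(\alpha_0)$.
\item By Lemma~\ref{lem:layout}(3), the boosters contribute $-L\,dt^-(\tilde w)$, of size at most $L\delta$.
\end{itemize}
By the order of the parameters, we again have $c\le D\le C$.

\smallskip
\emph{Case 3: $\tilde q$ is in the zone $Z$ of a new parked plate.}
Put $N'=NS^m$. Before $(\Rot^-)^{-1}$ is applied, the vector satisfies \eqref{eq:straight}. This map fixes $a$, and it depends on $a$ only through the coordinate $t$ of the parked plate. Hence
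\[
\tilde w_a=1,\qquad dt(\tilde w)=N',\qquad|\tilde w|\le C_0N'.
\]
The boosters contribute $TLN'$ to $d\Psi(\tilde w)$. All discs close to $\tilde q$ have amplitude at most $1$. Those whose tilted position does not contain $\tilde q$ contribute $O_0(TN')$ in total. The point $\tilde q$ lies in no new disc, and in at most one tilted old disc $i$. In that event, $\psi_i\circ(\Rot^-)^{-1}$ is locally the function \eqref{eq:disc} in untilted coordinates. It does not depend on $a$, so it contributes $O(\sqrt T)$ by \eqref{eq:straight}. As $L$ is large in terms of $n$, we conclude that
\begin{equation}\label{eq:case3}
d\Psi(\tilde w)\ge 2TN'.
\end{equation}

\smallskip
It remains to apply $k^+$ and $(P^s_{j+1})^{-1}$. Put $v=D(k^+\circ\Sh)\,\tilde w$. In Cases 1 and 2, the vector $D\Rot^+\tilde w$ is bounded by $C$. If $\tilde q$ is in a tilted new disc, the $a$-component of this vector is $d\nu(\tilde w)\in[1/2,2]$. In Case 3, $k^+$ is the identity near $\tilde q$.

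\smallskip
\emph{Suppose that $q'$ is in no zone $Z_0$ of a $u$-plate.} Then $\Wig^+$ plays no role. By \eqref{eq:profiles}, and since $\varphi=1$ on the support of $\omega$, we have $E\ge T\alpha_*\varphi/2$. In Cases 1 and 2, it follows that $d\Psi(\tilde w)\ge cT\mu^+$, while $v_a,v_c,v_y$ are bounded by $C$. In Case 3, we have \eqref{eq:case3}, $v_a=1$, and $|v_c|+|v_y|\le C_0N'$. In all three cases,
\[
v_b\ge cT\mu^+,\qquad |v_c|+\mu^+|v_a|+|v_y|\le (C/T)\,v_b .
\]
The map $(P^s_{j+1})^{-1}$ changes only the constants in these inequalities. The axis at $q'$ is $(1,0)$, and $C/T<\frac12T^{-1/2}$. This proves (a) and (b). On a $u$-plate we have $w'=v$, with $dt(v)=N\,d\nu(\tilde w)$ and $|v_y|\le C$. This proves (c).

\smallskip
\emph{Suppose that $q'$ is in the zone $Z_0$ of a $u$-plate.} Then we are in Case 1 or 2, and $w'=v$. We divide this vector by $N\,d\nu(\tilde w)$, and drop the terms that tend to $0$ uniformly as $N\to\infty$ with $T$ fixed. Before $\Wig^+$ is applied, what remains is $\partial_t+E\,\partial_b$. By \eqref{eq:profiles} and \eqref{eq:E},
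\[
E=(\sqrt S\lambda+\eta)\cos\theta,\qquad\text{with }\eta\ge0\text{ and }\eta\sin\theta=0 .
\]
By the definition of $\Phi$, the vector $D\Wig^+\partial_t$ has $t$-component $1+O_0(S^{-1/2})$ and $y$-component
\[
S^{-1/2}\lambda\sin\theta\,\partial_{y_1}+O_0(1/S).
\]
So the rescaled vector $v$ satisfies
\[
(v_b,Sv_y)=(\sqrt S\lambda+\eta)\,(\cos\theta,\sin\theta\,\partial_{y_1})+O_0(1),\qquad dt(v)=1+O_0(S^{-1/2}),
\]
and $v_c=0$. Finally, $\Wig^+$ changes the value of $\theta$ by $O_0(S^{-1/2})$. Hence $v$ satisfies the cone inequality at $q'$ with tolerance $C_0S^{-1/2}<\delta/4$. For large $N$, restoring the dropped terms leaves the tolerance below $\delta/2$. This proves (a) and (c).
\end{proof}

\subsection{Hyperbolicity and covering}\label{sec:gates}

Let $\Gamma^u_j$ be the union of the gates of the $u$-plates of time $j$, and define $\Gamma^s_j$ in the same way. A \emph{$u$-curve} of time $j$ is a $C^1$ curve tangent to $\Cone^u_j$. The next lemma says that the long $u$-curves in the gates behave like a robust covering collection in the sense of \cite{CHT}, and that every long $u$-curve leads to one of them.

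\begin{lemma}\label{lem:cover}
There is $\ell>0$ such that the following holds for $f_j$ and for every diffeomorphism sufficiently $C^1$-close to it. Every $u$-curve of time $j$ and length $\ell$ has a subcurve whose image is a $u$-curve of length $\ell$ contained in $\Gamma^u_{j+1}$.
\end{lemma}

\begin{proof}
Orient the curve so that $[w]>0$ for its tangent vectors. We have $|\Psi|\le CT$. By Proposition~\ref{prop:cones}(b), there is $\ell$, independent of $T,N,\eps$, such that the initial part of length $\ell-1$ has a point mapped by $f_j$ into the zone $Z$ of a $u$-plate.

Follow the image curve from this point. By (c), the coordinate $t$ increases and reaches $5$ before the curve ends, while $p$ changes by less than $0.1$. So the image crosses the gate from $t=4$ to $t=5$. By (c) again, this crossing has length at least $cT$, which exceeds $\ell$. All of this takes place well inside the region described in (c). On a slightly smaller region, (a) and (c) persist under $C^1$-small perturbations, so the argument applies to these as well.
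\end{proof}

For a vector $w$ at time $j$, put
\[
z_+=Nw_1,\qquad z_0=Nw_\nu,\qquad z_-=NS^mw_2 ,
\]
and consider the quadratic form
\[
Q_j(w)=z_+^2+2z_0^2-z_-^2+B|w_y|^2 .
\]
It has $n-1$ positive squares.

\begin{lemma}\label{lem:form}
If $B$ is large enough, $q\in\Gamma^u_j$ and $f_j(q)\in\Gamma^u_{j+1}$, then $Q_{j+1}(Df_j\,w)>Q_j(w)$ for every non-zero $w\in T_qM$.
\end{lemma}

\begin{proof}
We work in a flat limit, and use primes for the image vector. The point $P^u_j(q)$ lies in the gate of an old parked plate and in the gate of a new disc. Both $k^-$ and $k^+$ are the identity near it, and $\varphi=\varphi^\circ=1$ on gates. Therefore
\[
z'_-=z_0,\qquad z_0'=z_+,\qquad|w'_y|=S|w_y|,
\]
and \eqref{eq:disc} and \eqref{eq:booster} give
\[
w_1'=w_2+T\big(\alpha_*z_+-Lz_0+O(|w_1|+|w_\nu|+|w_y|)\big).
\]
We solve this equation for $z_0$, and use $\alpha_*/L\le1/10$:
\[
|z_0|\le\tfrac1{10}|z_+|+C|w_y|+\tfrac CN\big(|z_-|+|z_0|+|z_+|+|z'_+|\big).
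\]
For large $N$, this implies $4z_0^2\le\frac12(z_-^2+z_+^2+z_+'^{\,2})+C|w_y|^2$. Hence, for large $B$,
\begin{align*}
Q_{j+1}(w')-Q_j(w)&=z_-^2-3z_0^2+z_+^2+z_+'^{\,2}+B(S^2-1)|w_y|^2\\
&\ge z_0^2+\tfrac12(z_-^2+z_+^2)+|w_y|^2 .\qedhere
\end{align*}
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Define
\[
G=h\circ f_{r-1}\circ\dots\circ f_0 .
\]
This map is smooth, preserves $\vol$, and is isotopic to $h$. In the original metric, each $f_j$ moves points by at most a constant times $\eps$, and this constant does not depend on $\eps$. Since $r\eps\to0$, the map $G$ tends to $h$ uniformly as $\eps\to0$. Fix a small $\eps$.

The map $h$ carries the metric, the cones, the gates and the quadratic form of time $r$ to those of time $0$. By Proposition~\ref{prop:cones}(a) and its counterpart, $G$ satisfies the cone criterion with $\Cone_0^u$ and $\Cone^s_0$. So $G$ is partially hyperbolic with $\dim E^s=\dim E^u=1$. For $*\in\{u,s\}$, put
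\[
K^*=\{q:\ f_{j-1}\circ\dots\circ f_0(q)\in\Gamma^*_j\ \text{ for }0\le j<r\}.
\]
We check the two hypotheses of Proposition~\ref{prop:criterion} for $K^u$; the case of $K^s$ is symmetric.

By Lemma~\ref{lem:form}, $DG$ strictly increases $Q_0$ over $\Lambda_G(K^u)$. So this set is hyperbolic with unstable dimension $n-1$. A dominated splitting is determined by its dimensions, so the unstable bundle of this set is $E^{cu}$. This is hypothesis (1).

A map $g$ that is $C^1$-close to $G$ is given by the same composition, with $f_{r-1}$ replaced by a small perturbation. An unstable arc of $g$ is a $u$-curve, and it has an iterate of length at least $\ell$. From then on, we apply Lemma~\ref{lem:cover} at every step. This gives a nested sequence of compact subarcs. The forward orbit of a point in their intersection eventually stays in $K^u$. This is hypothesis (2).

Proposition~\ref{prop:criterion} now provides $f$ arbitrarily $C^1$-close to $G$. If it is close enough, then it is partially hyperbolic, isotopic to $h$, and in the given $C^0$-neighborhood of $h$.
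\end{proof}

\begin{proof}[Proof of Corollaries~\ref{corB} and~\ref{corC}]
Multiplication by the imaginary quaternions gives a 3-frame on $S^{4k+3}$, so Theorem~\ref{thmA} applies for $k\ge1$. Conversely, suppose that $S^n$ has a partially hyperbolic diffeomorphism. Then $n\ge4$ by \cite{BI}. One of the three bundles, or its complement, has rank between $2$ and $n/2$. This forces $n\equiv3\pmod4$, see \cite[\S27]{Steenrod}.

The manifolds in Corollary~\ref{corC} are orientable and have 3-frames. On $\bbT^n$, a linear map sends a constant 3-frame to another one, and the two are homotopic when $n\ge4$.
\end{proof}

\appendix
\section{Placing the plates}\label{app}

Lemma~\ref{lem:forest} asks for a sparse set that blocks every long line of sight. Probabilistic constructions of such sets in the plane appear in \cite{Alon}. We use the Lov\'asz local lemma \cite[Chapter 5]{AS} in the following form. Consider finitely many events, each of probability at most $\mathsf p$, and each mutually independent of all but at most $\mathsf d$ of the others. If $3\mathsf p(\mathsf d+1)\le1$, then with positive probability none of them occurs.

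\begin{proof}[Proof of Lemma~\ref{lem:forest}]
All distances refer to $d$. As $\eps\to0$, balls of any fixed radius become Euclidean in the linearly rescaled charts, uniformly in the choices made.

Let $X$ be a maximal $10^{-3}$-separated subset of $M$. Independently for each point of $X$, choose the label $u$, the label $s$, or no label, each with probability $1/3$. \emph{Keep} a labelled point if there is no other labelled point within distance $10$. The kept points satisfy (1).

A ball of radius $10$ contains at most $C(n)$ points of $X$. So a given point is kept, with a given label, with probability at least some $\mathsf p_0=\mathsf p_0(n)>0$. These events are independent for points at mutual distance greater than $20$.

For each pair of points of $X$ at distance between $H-1$ and $H+1$, fix a segment that joins them. Every segment of length $H$ is within Hausdorff distance $1/300$ of one of these. For each fixed segment, select $\lfloor H/40\rfloor$ points of $X$ within $10^{-3}$ of it, at mutual distance greater than $20$. For each label, consider the event that none of the selected points is kept with that label.

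This event has probability at most $(1-\mathsf p_0)^{\lfloor H/40\rfloor}$. It depends only on the labels within $H+20$ of an endpoint. It is therefore mutually independent of all but at most $C(n)H^{2n}$ of the other events. For large $H$, depending only on $n$, the local lemma gives a choice of labels for which none of the events occurs. The kept points then satisfy (2).
\end{proof}

\end{document}
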